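\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\ST}{\mathcal{ST}_{\geq 0}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Counting planar graphs with nonnegative curvature]{The number of planar graphs with nonnegative curvature and the entropy of square-triangle tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of planar graphs with nonnegative combinatorial curvature, faces of degree at most four and sublinear diameter grows exponentially in the number of vertices, at the rate $\log108-2\sqrt3\log(2+\sqrt3)$. The patches of the infinite graphs attaining the first gap of the total curvature grow at the same rate. The main step is a proof of the formula predicted by Widom and Kalugin for the entropy of square-triangle tilings of the plane. Moreover, we show that maximal entropy forces the tile frequencies to have twelvefold symmetry.
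\end{abstract}
\maketitle
\tableofcontents
Mathematics Subject Classification 2020: 05C10, 05C30, 52C20, 82B23.

\section{Introduction}\label{s:intro}
In this paper a planar graph $G=(V,E,F)$ is a tessellation of the sphere or of the plane. Thus its faces are discs with finitely many sides, every edge separates two faces, two closed faces share at most a vertex or an edge, and all vertices and faces have degree at least three. The \emph{combinatorial curvature} of a vertex $x$ is
$$\Phi(x)=1-\frac{\deg(x)}{2}+\sum_{\sigma\in F:x\in\overline\sigma}\frac1{\deg(\sigma)}.$$
If each face is made into a regular polygon with unit sides, one obtains the \emph{polygonal surface} $S(G)$, and $2\pi\Phi(x)$ is its angle defect at $x$.

The curved part of a graph with $\Phi\geq0$ is well understood. A graph with $\Phi>0$ is finite \cite{DM07}, and has at most $208$ vertices unless it is a prism or an antiprism \cite{Gh23}. An infinite graph with $\Phi\ge0$ has finitely many curved vertices \cite{CC08}, and at most $132$ if all faces have degree at most $42$ \cite{HS18}. For the total curvature $\Phi(G)=\sum_x\Phi(x)$, Hua and Su proved the following.

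\begin{theorem}[Theorem~1.1 in \cite{HS17a}, Theorem~1.3 in \cite{HS17b}]\label{thm:HS}
The total curvature of an infinite planar graph $G$ with nonnegative curvature is one of $0,\frac1{12},\frac2{12},\dots,1$. If it is $\frac1{12}$, then $S(G)$ is isometric to one of two surfaces, a cone or a frustum over a hendecagon.
\end{theorem}

These results describe the surface and say little about the graph. As is pointed out in \cite{HS17b}, the graphs resist classification already when the curvature vanishes. Our aim is to count them.

If all faces are triangles, or all are squares, the finite graphs with nonnegative curvature correspond to lattice points, and their number grows polynomially. This is due to Thurston \cite{Th98} and to Engel and Smillie \cite{ES18}. We consider the class $\ST$ of planar graphs with nonnegative curvature in which both triangles and squares are allowed as faces. This is the basic case for the flat part of a graph: every edge-to-edge tiling of the plane by regular polygons, other than the one of pattern $(4,8,8)$, becomes a square-triangle tiling when its hexagons and dodecagons are subdivided, see \cite{GS87}.

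Let $\mathcal G(n,\delta)$ be the set of isomorphism classes of graphs in $\ST$ with at most $n$ vertices and diameter at most $\delta n$. Put
$$h=\log108-2\sqrt3\,\log(2+\sqrt3)=0.120055\ldots$$

\begin{theorem}\label{mainthm}
For every $\varepsilon>0$ there is $\delta_0>0$ such that, for $0<\delta<\delta_0$ and all large $n$,
$$e^{(h-\varepsilon)n}\leq\sharp\,\mathcal G(n,\delta)\leq e^{(h+\varepsilon)n}.$$
All but an exponentially small fraction of these graphs have $(2\sqrt3-3)n$ squares and $(8-4\sqrt3)n$ triangles, up to an error $\varepsilon n$.
\end{theorem}

The condition on the diameter excludes long thin tubes and cannot be dropped, see Example~\ref{ex:thin}. For infinite graphs in $\ST$, we show in Corollary~\ref{coro:infinite} that the patches occurring with total curvature $\frac1{12}$ grow at the same rate $h$. So the metric rigidity in Theorem~\ref{thm:HS} costs no entropy. We do not determine the growth rate when larger faces are counted as well.

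Theorem~\ref{mainthm} rests on the flat case. A \emph{puzzle} on a region of the triangular lattice is a labeling of its edges by $0,1,2$ such that every small triangle reads $000$, $222$ or, in counterclockwise cyclic order, $012$. Puzzles encode square-triangle tilings with the same vertices, the edges labeled $1$ being diagonals of the squares, see Section~\ref{s:pre}. Let $Z(K)$ be the number of puzzles on a $K\times K$ lattice parallelogram, with no condition on the boundary.

\begin{theorem}\label{thm:entropy}
$$\lim_{K\to\infty}K^{-2}\log Z(K)=h.$$
Under any translation invariant probability measure on the puzzles of the plane which has entropy $h$, every edge carries the labels $0,1,2$ with the probabilities $1-\frac1{\sqrt3}$, $\frac2{\sqrt3}-1$, $1-\frac1{\sqrt3}$.
\end{theorem}

In particular, at maximal entropy the three orientations of the square are equally frequent, and so are the four orientations of the triangle.

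The constant $h$ comes from the physics of quasicrystals. Widom \cite{Wi93} found a Bethe ansatz for square-triangle tilings and solved it numerically. Kalugin \cite{Ka94} derived the closed form. He assumed that the Bethe roots of the leading eigenvalue condense on two curves, and solved the resulting equations in a part of the phase diagram. That the entropy is largest at the point of highest symmetry is the first random tiling hypothesis of Henley \cite{He91}. As far as we know, neither statement had been proved for this model.

Our proof needs no information on the position of the Bethe roots. We describe the leading eigenvalue of the transfer matrix exactly in two ways. First, it is read off from five Laurent polynomials satisfying the pentagon recurrence. Their logarithms give a map to a flat cone of angle $\frac{5\pi}3$, and the Dirichlet principle yields an upper bound for all tile densities at once. Second, it is read off from a positive solution of a difference equation on an L-shaped domain. Comparison with an explicit solution of the limiting differential equation yields the matching lower bound.

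Several ingredients are borrowed. The lattice form of the tilings and its integrability are due to de Gier and Nienhuis \cite{GN97}. Puzzles arose in Schubert calculus \cite{KT03,KTW04} and were related to the tilings in \cite{Pu08,ZJ09}. We use Lam's commuting operators \cite{La06,La08}, and our use of positive Toeplitz minors is suggested by Rietsch's work on quantum cohomology \cite{Ri03}. The cone is the tropicalization of the cluster surface of type $A_2$, see \cite{GHK15}.

The paper is organized as follows. Section~\ref{s:pre} contains the algebra of the transfer matrix and a sharp inequality on the circle. Theorem~\ref{thm:entropy} is proved in Section~\ref{s:proof}. In Section~\ref{s:examples} we construct curved graphs from puzzles, and in Section~\ref{s:app} we deduce Theorem~\ref{mainthm} and its analogue for infinite graphs.

\section{Preliminaries}\label{s:pre}
\subsection{Puzzles}\label{s:puzzles}
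A \emph{flat disc} is a disc glued from unit triangles and squares, with total angle $2\pi$ at the interior vertices and at most $2\pi$ at the boundary vertices. Each interior vertex lies on an even number of squares. Hence the edges can be labeled by $0$ and $2$ so that the sides of a triangle agree and adjacent sides of a square differ. In each square, draw with the label $1$ the diagonal for which both halves read $012$, and then make all triangles equilateral. Around a vertex the right angles become $\frac\pi3$ and $\frac{2\pi}3$ alternately. So the new disc is again flat, and it develops into the triangular lattice.

Conversely, a puzzle on the plane or on a cylinder gives a flat square-triangle tiling: delete the edges labeled $1$ and turn those labeled $2$ by $\frac\pi6$. The puzzle rules are invariant under the rotations of the lattice, and under its reflections combined with the exchange $0\leftrightarrow2$.

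Our parallelograms have sides in the directions $0$ and $\frac\pi3$. In a horizontal row, the base of an upward triangle allows the following labels on its left and right sides:
\begin{equation}\label{eq:up}0\to00\text{ or }21,\qquad1\to02,\qquad2\to22\text{ or }10.\end{equation}
The left and right sides of a downward triangle determine its top:
\begin{equation}\label{eq:down}00,\,12\to0,\qquad20\to1,\qquad22,\,01\to2.\end{equation}
Each of the following two choices in \eqref{eq:up} gives a row over any word.
\begin{enumerate}[(R1)]
\item Use $0\to00$ and $2\to10$, except that $2\to22$ in the runs of $2$'s preceded by $1$. This moves every run of $2$'s one place to the left: $x2^k$ becomes $2^kx$.
\item Use $2\to22$ and $0\to21$, except that $0\to00$ in the runs of $0$'s followed by $1$. This fixes the $0$'s and replaces every other letter by the next nonzero letter.
\end{enumerate}

\begin{lemma}\label{lem:pad}
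Any two words of length $M$ are the left and right sides of a puzzle on the parallelogram of height $M$ and width $4M$.
\end{lemma}
\begin{proof}
Apply (R2) $M$ times to a word of length $M$, feeding in the letter $2$ on the right. This removes all letters $1$. Then $M$ steps of (R1), feeding in $0$, lead to $0^M$. By a half turn, $2M$ further rows lead from $0^M$ to any word. Now exchange rows and columns by a reflection.
\end{proof}

\subsection{The transfer matrix}
Fix integers $a,b,d\geq1$ and put
$$L=a+b+d,\qquad A=a+d,\qquad B=b+d.$$
We consider words indexed by $\Z/L\Z$ with $a$ letters $0$, $d$ letters $1$ and $b$ letters $2$. Let $T(w,v)$ be the number of cylindrical rows with bottom $w$ and top $v$. Matrices act on words from the right, so products are read from left to right.

Cut a row into rhombi, and say that a slanted side with label $l$ \emph{carries} the letter $l-1$ mod $3$. By \eqref{eq:up} and \eqref{eq:down}, a rhombus changes the pair (left carrier, bottom) into the pair (top, right carrier) according to the operator
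$$R:\qquad10\mapsto01,\qquad x2\mapsto x2+2x,\qquad2x\mapsto x2+2x\qquad(x=0,1),$$
which kills the other pairs. In particular, $T$ preserves $a,b,d$.

Let $u_i$ exchange $w_i$ and $w_{i+1}$ if $w_i>w_{i+1}$, and kill $w$ otherwise. Put $H=\sum_iu_i$ and $w_*=0^a1^d2^b$. The moves $u_i$ lead from any word to $w_*$. From $w_*$ they lead to its rotations (move a $2$ across $0^a1^d$), and hence to $2^b1^d0^a$ (move $2^b$ across $0^a$), from which any word can be reached. So $H$ is irreducible. Let $\psi>0$ be its Perron eigenvector, that is, $\sum_vH(w,v)\psi(v)$ is a constant multiple of $\psi(w)$. It is rotation invariant, and it is an eigenvector of every matrix commuting with $H$.

\begin{lemma}\label{lem:comm}
$T$ commutes with $H$. If $v$ is obtained from $w$ by at most $m\leq L$ disjoint adjacent transpositions, then $|\log\psi(v)-\log\psi(w)|\leq m\log(3eL/m)$.
\end{lemma}
\begin{proof}
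Let $N$ fix the pair $22$ and kill the others; this is the equivariant piece of \cite{KT03}. Put $R'=R+zN$, and define $T(z)$ like $T$, with $R'$ in place of $R$. On words of length three, with the index $i$ referring to the places $i,i+1$, we have
\begin{equation}\label{eq:local}u_2R'_1R'_2-R'_1R'_2u_1=N_1R'_2-R'_1N_2.\end{equation}
Indeed, for $x=0,1$ both sides send $x22$ and $2x2$ to $-x22$, and send $22x$ to $22x+2x2$. Both sides kill $222$. On words with at most one letter $2$ all four terms vanish, except that each term on the left sends $120$ and $210$ to $012+021$. Inserting \eqref{eq:local} at every place of the row, we write $HT(z)-T(z)H$ as a telescoping sum, which is zero.

Let $D$ be the coefficient of $z^{b-1}$ in $T(z)$. It counts the rows in which exactly one bottom letter $2$ meets a carrier other than $2$. Such a row is determined by the place where the carrier ceases to be $2$, so the row sums of $D$ are at most $L$. The transpositions $02\to20$ and $12\to21$ occur in $D$. Reversing the words and exchanging $0\leftrightarrow2$ preserves $H$, and gives in the same way a matrix $D'$ in which $01\to10$ occurs.

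The nonnegative matrix $H+D+D'$ thus contains every adjacent transposition of different letters, and its eigenvalue on $\psi$ is at most $3L$. Since $k$ disjoint transpositions can be made in $k!$ orders, $k!\,\psi(v)\leq(3L)^k\psi(w)$ for some $k\le m$. The same holds with $v$ and $w$ exchanged.
\end{proof}

Let $\Lambda=\Lambda(a,b,d)$ be the eigenvalue of $T$ on $\psi$. As $\psi>0$, it is the spectral radius of $T$.

\subsection{Two descriptions of the eigenvalue}
The $u_i$ satisfy the relations of the affine nilCoxeter algebra. For $0\leq k<L$, let $H_k$ be the sum of all products of $k$ different $u_i$ in which $u_i$ precedes $u_{i+1}$ whenever both occur, with one term for each set of indices. Then $H_1=H$. Put $H_k=0$ for $k<0$. We need the following result, which is also summarized in \cite[Section~1]{BBTZ}.

\begin{theorem}[Lam \cite{La06,La08}, Lapointe--Morse \cite{LM07}]\label{thm:lam}
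The $H_k$ commute. Let $\lambda$ be a partition with $r$ rows and $\lambda_1+r\leq L$, and let $u_\lambda$ be the product of the $u_{j-i}$ over the cells $(i,j)$ of $\lambda$, read row by row. Then $\det(H_{\lambda_i-i+j})_{i,j\le r}-u_\lambda$ is a linear combination of products whose first factor is some $u_i$ with $i\neq0$.
\end{theorem}

Let $h_k$ be the eigenvalue of $H_k$ on $\psi$, and put $\tau_\lambda=\det(h_{\lambda_i-i+j})$. Every $u_i$ with $i\ne0$ kills $w_*$. Hence, for $\lambda$ as in the theorem,
\begin{equation}\label{eq:tau}\tau_\lambda=\psi(w_*u_\lambda)/\psi(w_*),\end{equation}
where $\psi(0)=0$. Here the cell $(i,j)$ moves the $i$-th last letter of $w_*$ across its $j$-th letter. We write $\tau(i,j)$ for the rectangle with $j$ rows of length $i$, and put
$$\mathcal D=([0,A]\times[0,b])\cup([0,a]\times[0,B]).$$

\begin{lemma}\label{lem:Q}
The function $\tau$ is positive on $\mathcal D\cap\Z^2$, and $\log\tau$ is concave along its rows and columns. At the interior points,
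\begin{equation}\label{eq:Q}\tau(i,j)^2=\tau(i+1,j)\tau(i-1,j)+\tau(i,j+1)\tau(i,j-1).\end{equation}
On the two sides of $\mathcal D$ which meet at $(a,b)$, we have $\tau(a+k,b)=\tau(a,b+k)=\Lambda^{d-k}$ for $0\leq k\leq d$. On the other four sides $\tau=1$. In particular, $\Lambda\ge1$ and $\tau\ge1$ on $\mathcal D\cap\Z^2$.
\end{lemma}
\begin{proof}
Let $i,j\geq1$ and $i+j\leq L$. By \eqref{eq:tau}, $\tau(i,j)$ is positive if the last $j$ letters of $w_*$ exceed the first $i$, that is, if $(i,j)\in\mathcal D$. Otherwise it is zero. On the four outer sides $w_*u_\lambda$ is a rotation of $w_*$, so $\tau=1$.

Equation \eqref{eq:Q} is the Desnanot--Jacobi identity, and it holds whenever $i+j<L$. It gives the concavity. It also shows that $\log\tau$ is affine on the two inner sides, because $\tau$ vanishes just outside them. Finally, by \eqref{eq:up} and \eqref{eq:down} there is exactly one row over $w_*$, and its top is $0^a1^{d-1}2^b1$. This is a rotation of $w_*u_\lambda$ for the rectangle with $b$ rows of length $A-1$. Hence $\tau(A-1,b)=\Lambda$.
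\end{proof}

\begin{lemma}\label{lem:pent}
There are Laurent polynomials $y_k(z)$, $k\in\Z/5\Z$, such that
\begin{equation}\label{eq:pent}y_{k-1}y_{k+1}=1-y_k,\end{equation}
with the following behavior:
\begin{align*}
z\to0&:\quad|y_1|\sim|y_2|\sim\Lambda|z|^{-L},\quad|y_0|,|y_3|\to1,\quad y_4\to0;\\
z\to\infty&:\quad|y_0|\sim|z|^A,\quad|y_3|\sim|z|^B,\quad|y_4|\sim|z|^{A+B},\quad y_1,y_2\to0.
\end{align*}
\end{lemma}
\begin{proof}
The polynomials $f=\sum_{k<L}\tau(k,1)z^k$ and $g=\sum_{k<L}\tau(1,k)(-z)^k$ have degrees $A,B$ and leading coefficients $\pm1$. By the relation between complete and elementary symmetric functions, $fg\equiv1$ mod $z^L$.

Let $\tau(a,b)Q(z)$ be the determinant of size $b+1$ whose first $b$ rows are $(h_{a-i+j})_j$ and whose last row is $(z^b,\dots,z,1)$. Then $Q(0)=1$, and $Q$ has degree $b$ and leading coefficient $\pm\tau(a+1,b)/\tau(a,b)=\pm\Lambda^{-1}$. The coefficient of $z^n$ in $\tau(a,b)Qf$ is the same determinant with last row $(h_{n-b},\dots,h_n)$. For $n=a$ it is $\tau(a,b+1)$. For $a<n\leq a+b$ two rows coincide. For $a+b<n<L$ it is $\pm\tau_\lambda$ with $\lambda=(n-b,(a+1)^b)$, which vanishes by \eqref{eq:tau} since $\lambda$ contains the cell $(b+1,a+1)$.

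Thus $Qf=P-cz^L$, where $P(0)=1$ and $P$ has degree $a$ and leading coefficient $\Lambda^{-1}$. Multiplying by $g$ and comparing degrees, we get $Pg=Q-c'z^L$. The leading coefficients give $|c|=|c'|=\Lambda^{-1}$. Now take
$$y_0=-\frac{c'}cf,\quad y_1=\frac P{cz^L},\quad y_2=\frac Q{c'z^L},\quad y_3=-\frac c{c'}g,\quad y_4=1-fg.$$
Then \eqref{eq:pent} holds for $k=1,2,4$, and these three relations imply the other two.
\end{proof}

\subsection{An inequality on the circle}
Put $\kappa=\frac{\sqrt3}2$ and
$$C_0=\int_0^\infty\frac{\tanh x}{2x(\cosh2x+\kappa)}\,dx.$$
By partial fractions and Gauss's formula for the digamma function at rational points,
\begin{align}
4(1-\kappa)C_0&=2\int_0^\infty\Big(\frac{\sinh2x}{\cosh2x+\kappa}-\tanh x\Big)\frac{dx}x\notag\\
&=\sum_{n\geq0}\Big(\frac1{n+\frac5{12}}+\frac1{n+\frac7{12}}-\frac2{n+\frac12}\Big)=h.\label{eq:C0}
\end{align}
So $C_0=0.224\ldots>\frac16$. For a function $y$ on the unit circle, we denote by $\langle y\rangle$ its mean, by $y^\pm$ its positive and negative parts, and by $2\pi\|y\|^2$ the Dirichlet integral of its harmonic extension to the disc.

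\begin{lemma}\label{lem:circle}
For real $y$ with $\|y\|<\infty$,
$$\langle y^+\rangle\langle y^-\rangle\leq C_0\,\mathcal N(y),\qquad\text{where }\ \mathcal N(y)=\cos^2\tfrac\pi{12}\,\|y\|^2+\sin^2\tfrac\pi{12}\,\big\||y|\big\|^2.$$
\end{lemma}
\begin{proof}
We have $\mathcal N(y)=\kappa\|y\|^2+(1-\kappa)(\|y^+\|^2+\|y^-\|^2)$. Symmetric decreasing rearrangement does not increase $\|\cdot\|$, see \cite{BT76}. So we may assume that $y^+$ and $y^-$ are nonzero and supported on complementary arcs. Map the disc conformally onto the strip $0<\im\zeta<\pi$ so that these arcs become the upper and lower sides and the center goes to $i\pi(1+\eta)/2$, with $|\eta|<1$. Then $y^\pm$ become functions in $L^2(\R)$, with Fourier transforms $p_\pm(k)$. Writing $x=\pi k/2$, we have
\begin{gather*}
\mathcal N(y)=\frac1{8\pi^2}\int_\R\frac{(\cosh2x+\kappa)|p_++p_-|^2+(\cosh2x-\kappa)|p_+-p_-|^2}{\sinh2x}\,k\,dk,\\
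\langle y^\pm\rangle=\frac1{2\pi}\int_\R p_\pm\frac{\sinh(1\pm\eta)x}{\sinh2x}\,dk.
\end{gather*}
Put $I_1=\int_0^x\cosh u\cosh\eta u\,du$ and $I_2=\int_0^x\sinh u\sinh\eta u\,du$. The Cauchy--Schwarz inequality gives
$$\frac{4\langle y^+\rangle\langle y^-\rangle}{1-\eta^2}\leq\Big(\frac{\langle y^+\rangle}{1+\eta}+\frac{\langle y^-\rangle}{1-\eta}\Big)^2\leq4C(\eta)\mathcal N(y),$$
where
$$C(\eta)=\int_0^\infty\Big(\frac{I_1^2}{\cosh2x+\kappa}+\frac{I_2^2}{\cosh2x-\kappa}\Big)\frac{dx}{x\sinh2x}.$$
It remains to show that $(1-\eta^2)C(\eta)\leq C_0$. By Cauchy--Schwarz again,
\begin{align*}
I_1^2&\leq\sinh^2x+\sinh x\int_0^x\cosh u\sinh^2\eta u\,du,\\
I_2^2&\leq(\cosh x-1)\int_0^x\sinh u\sinh^2\eta u\,du.
\end{align*}
Both $\frac{\sinh x}{\sinh2x(\cosh2x+\kappa)}$ and $\frac{\cosh x-1}{\sinh2x(\cosh2x-\kappa)}$ are at most $2e^{-3x}$. The first bound is clear. With $r=e^{-x}$, the second follows from $1-r\leq(1+r)(1-\sqrt3r^2+r^4)$, which holds because $r(\sqrt3-r^2)<1$. Exchanging the integrals, we get
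$$C(\eta)-C_0\leq\frac23\int_0^\infty e^{-2u}\sinh^2\eta u\,\frac{du}u=\frac16\log\frac1{1-\eta^2}\leq\frac{C_0\eta^2}{1-\eta^2}.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{thm:entropy}}\label{s:proof}
We bound $\Lambda$ from above and from below, and then pass from cylinders to the plane. Define
$$\Theta(a,b,d)=\frac{C_0}2(A+B)\Big(1-\frac{d^2}{AB}\Big).$$
This function is homogeneous of degree one and extends continuously to the closed simplex $a+b+d=1$. On the simplex $A+B=1+d$, and $4AB\leq(1+d)^2$ together with \eqref{eq:C0} gives
\begin{equation}\label{eq:max}\Theta\leq\frac{C_0}2\Big(8-3(1+d)-\frac4{1+d}\Big)\leq\frac{C_0}2(8-4\sqrt3)=h.\end{equation}
Equality holds only for $a=b$ and $d=\frac2{\sqrt3}-1$.

\subsection{The upper bound}
\begin{prop}\label{prop:upper}
If $L\to\infty$ and $(a,b,d)/L$ converges, then $\log\Lambda\leq\Theta(a,b,d)+o(L)$.
\end{prop}
\begin{proof}
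If the limit is a vertex of the simplex, then there are only $e^{o(L)}$ words, and the claim is trivial. We exclude this case. Put $s=L^{-1}\log\Lambda\geq0$, and define $\sigma>0$ by $\Theta(a,b,d)=8C_0\sigma^2L$. Then $A/L$, $B/L$ and $\sigma$ stay away from zero, and $\sigma\leq\sin\frac\pi{12}$ by \eqref{eq:max}. We write $t=\log|z|$. All implied constants are independent of $L$.

\smallskip\noindent{\bf Step 1. A map to a cone.}
Consider the flat cone with polar coordinates $\rho\geq0$ and $\theta\in\R/\frac{5\pi}3\Z$. Put $c_\alpha(\theta)=(\cos\dist(\theta,\alpha))^+$. For $\frac{k\pi}3\leq\alpha\leq\frac{(k+1)\pi}3$, write $e^{i\alpha}=pe^{ik\pi/3}+qe^{i(k+1)\pi/3}$ with $p,q\geq0$, and define
$$l_\alpha=p\log|y_k|+q\log|y_{k+1}|,\qquad g_\alpha=l_\alpha^+,$$
with $y_k$ from Lemma~\ref{lem:pent}. The function $g_\alpha$ is subharmonic and locally Lipschitz on $\C^*$, and the measure $\Delta g_\alpha$ is supported on $\{l_\alpha=0\}$. We claim that there is a Borel map $W=(\rho,\theta)$ from $\C^*$ to the cone such that, for all $\alpha$,
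\begin{equation}\label{eq:trop}
g_\alpha=\rho\,c_\alpha(\theta)+O(1),\qquad\rho\dist\big(\theta,\{\alpha\pm\tfrac\pi2\}\big)=O(1)\ \text{ on }\{l_\alpha=0\}.
\end{equation}

Where all $|y_k|\leq2$, take $\rho=0$. Elsewhere, by the cyclic symmetry of \eqref{eq:pent}, we may assume that $|y_1|$ is the largest. Put $\xi=\log^+|y_0|$ and $\eta=\log^+|y_2|$. By \eqref{eq:pent} we have, up to $O(1)$,
\begin{gather*}
\log|y_0|=\xi,\qquad\log|y_1|=\xi+\eta,\qquad\log|y_2|=\eta,\\
\log|y_3|\leq-\xi,\qquad\log|y_4|\leq-\eta,
\end{gather*}
with equality for $y_3$ if $\eta\geq1$, and for $y_4$ if $\xi\geq1$. Define $W$ by $\theta\in[\frac\pi6,\frac\pi2]$, $\rho\cos\theta=\xi$ and $\rho\cos(\theta-\frac{2\pi}3)=\eta$.

For $-\frac\pi3\leq\alpha\leq\pi$ we get $l_\alpha\leq\rho\cos(\theta-\alpha)+O(1)$, with equality unless $\rho\cos(\theta-\alpha)\leq O(1)$. This gives \eqref{eq:trop}. For $\pi\leq\alpha\leq\frac{4\pi}3$ we have $c_\alpha(\theta)=0$ and $l_\alpha\leq-p\xi-q\eta+O(1)$. If here $l_\alpha=0$ and, say, $p\geq q$, then $\xi$ and $q\rho$ are bounded. Hence $\rho|\theta-\frac\pi2|$ and $\rho|\alpha-\pi|$ are bounded, which proves the claim.

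Let $n_j$ be the point $(\frac2{\sqrt3},\frac{(2j+1)\pi}6)$ of the cone, and put $\gamma_0=Ln_1$ and $\gamma_\infty=Bn_3+An_4$. By Lemma~\ref{lem:pent},
\begin{equation}\label{eq:ends}W=(s-t)\gamma_0+O(1)\ \text{ near }0,\qquad W=t\gamma_\infty+O(1)\ \text{ near }\infty.\end{equation}

\smallskip\noindent{\bf Step 2. An energy identity.}
For some $k=O(L)$, the function $g_\alpha+kt$ is Lipschitz in $z$ near $0$, and by \eqref{eq:ends} its value at $0$ is $ks+O(1)$. For some $k'=O(L)$, the function $g_\alpha-k't$ is Lipschitz in $1/z$ near $\infty$, with value $O(1)$. So $\Delta g_\alpha$ has mass $O(L)$ on $\C^*$, and Green's formula gives
\begin{equation}\label{eq:green}\int g_{\alpha'}\Delta g_\alpha=\int g_\alpha\Delta g_{\alpha'}+O(L).\end{equation}
Split $\Delta g_\alpha$ into two parts according to which of $\alpha\pm\frac\pi2$ is nearer to $\theta$, and let $\Gamma_\alpha^\pm$ be the integrals of $\rho$ against these parts. By \eqref{eq:trop}, a Lipschitz function $f$ satisfies
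$$\int\rho f(\theta)\Delta g_\alpha=f(\alpha+\tfrac\pi2)\Gamma^+_\alpha+f(\alpha-\tfrac\pi2)\Gamma_\alpha^-+O(L\operatorname{Lip}f).$$
For $\frac\pi6\leq\alpha-\alpha'\leq\frac\pi2$, equation \eqref{eq:green} therefore says that $\Gamma_\alpha^-=\Gamma_{\alpha'}^++O(L)$. Hence there is a number $\Gamma$ such that $\Gamma_\alpha^\pm=\Gamma+O(L)$ for all $\alpha$.

We have $c_\alpha''+c_\alpha=\delta_{\alpha-\pi/2}+\delta_{\alpha+\pi/2}$, and translation by $\pi$ has order five on $\R/\frac{5\pi}3\Z$. So $2\delta_\theta$ is an alternating sum of five such measures, for every $\theta$. Also, $f''+f=0$ has no nonzero solution on this circle. Let now $\Psi=\rho f(\theta)$ be continuous and linear on each of four sectors, with Lipschitz constant $O(1/L)$. It follows that $f=\sum m_\alpha c_\alpha$ is a finite sum with $\sum|m_\alpha|=O(1/L)$. Put $\widehat\Psi=\sum m_\alpha g_\alpha$. Then
\begin{equation}\label{eq:energy}
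\widehat\Psi=\Psi\circ W+O(\tfrac1L),\qquad-\int_{\C^*}\widehat\Psi\cdot\Delta\widehat\Psi=\Gamma\int(|f'|^2-|f|^2)\,d\theta+O(\tfrac1L).
\end{equation}
The same holds for functions $\Psi$ with values in $\R^2$.

\smallskip\noindent{\bf Step 3. The test functions.}
The rays through $\gamma_0$ and $\gamma_\infty$ cut the cone into two sectors $S_\pm$ of angles less than $\pi$. In $S_+$, up to the common factor $\frac43$,
\begin{gather*}
|\gamma_0|^2=L^2,\qquad|\gamma_\infty|^2=A^2+AB+B^2,\\
\gamma_0\cdot\gamma_\infty=-L(A+\tfrac B2),\qquad|\gamma_0\wedge\gamma_\infty|=\kappa LB.
\end{gather*}
In $S_-$ the same holds with $A$ and $B$ exchanged. Write the points of each sector as $\xi\gamma_0+\eta\gamma_\infty$ with $\xi,\eta\geq0$, and define
$$U=\xi-\eta,\qquad Y=\frac{4\sigma\min(\xi,\eta)}{A+B}\times\begin{cases}B&\text{on }S_+,\\-A&\text{on }S_-.\end{cases}$$
For $0\leq\phi\leq\frac\pi4$, define the acute angle $\beta$ by $\sin\beta\cos\phi=\sigma$, and let each of $e_0,e_\infty$ be one of the vectors $(\cos\phi,\pm\sin\phi)$. We take
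$$\Psi=U^+e_0+U^-e_\infty+(|Y|\sin\beta,\,Y\cos\beta).$$

A sector spanned by vectors $p,q$, on which $\Psi$ is linear, contributes
$$\frac1{|p\wedge q|}\Big[(p\cdot q)\Big(\frac{|\Psi(p)|^2}{|p|^2}+\frac{|\Psi(q)|^2}{|q|^2}\Big)-2\Psi(p)\cdot\Psi(q)\Big]$$
to $\int(|f'|^2-|f|^2)$. Let $v_\pm$ be the value of $\Psi$ at $\gamma_0+\gamma_\infty\in S_\pm$. Summing over the four sectors, we find that this integral is a multiple of
\begin{multline*}
\frac{AB-d^2}L+A|v_+|^2+B|v_-|^2-2(Av_++Bv_-)\cdot(e_0+e_\infty)\\
=\frac{AB-d^2}L-\frac{16\sigma^2AB}{A+B},
\end{multline*}
which is zero by the definition of $\sigma$. So \eqref{eq:energy} gives $\int\widehat\Psi\cdot\Delta\widehat\Psi=O(1/L)$.

\smallskip\noindent{\bf Step 4. The Dirichlet principle.}
The continuous function $\widehat U$ tends to $+\infty$ at $0$ and to $-\infty$ at $\infty$. By smoothing and Sard's theorem, there is a smooth Jordan curve which separates $0$ from $\infty$ and on which $|\widehat U|\leq1/L$. Let $F_0,F_\infty$ map the unit disc conformally onto its two sides, with $|F_0(w)|\sim r_0|w|$ and $|F_\infty(w)|^{-1}\sim r_\infty|w|$ as $w\to0$. Lavrentiev's inequality for disjoint domains says that $r_0r_\infty\leq1$, see \cite{Du14}.

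For $j=0,\infty$ put $V_j=\widehat\Psi\circ F_j+e_j\log|w|$. By \eqref{eq:ends}, these functions are Lipschitz on the disc, and $V_0(0)=(s-\log r_0)e_0$ and $V_\infty(0)=-(\log r_\infty)e_\infty$ up to $O(1/L)$. Integration by parts gives
$$-\frac1{2\pi}\int_{\C^*}\widehat\Psi\cdot\Delta\widehat\Psi=s-\log(r_0r_\infty)+\sum_j\Big(\frac1{2\pi}\int_{|w|<1}|\nabla V_j|^2-2e_j\cdot\langle V_j\rangle\Big).$$
By Step 3 and the Dirichlet principle,
\begin{equation}\label{eq:dir}s\leq\sum_j\big(2e_j\cdot\langle V_j\rangle-\|V_j\|^2\big)+O(1/L).\end{equation}
On the unit circle, $V_j=(|Y_j|\sin\beta,Y_j\cos\beta)+O(1/L)$, where $Y_j=\widehat Y\circ F_j$ does not depend on $\phi$, $e_0$ or $e_\infty$. We choose the sign in $e_j$ opposite to that of $\langle Y_j\rangle$, and put $k=\sigma^{-1}\sin\phi\cos\beta$. Then
$$e_j\cdot\langle V_j\rangle=\sigma\big(\langle|Y_j|\rangle-k|\langle Y_j\rangle|\big)+O(1/L).$$
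Note that $\cos^2\beta\geq\kappa$, that $k=0$ for $\phi=0$, and that $k>2$ for $\phi=\frac\pi4$.

Take first $\phi=\frac\pi4$. Since $\langle|Y_j|\rangle\leq|\langle Y_j\rangle|+2\|V_j\|+O(1/L)$, inequality \eqref{eq:dir} shows that $\|V_j\|$ and $\langle Y_j\rangle$ are bounded. So every subsequence has a further subsequence along which $s$ converges and the $Y_j$ converge in $L^2$. We keep the same letters for the limits. By lower semicontinuity, \eqref{eq:dir} gives for every $\phi$
$$s\leq\sum_j\Big(2\sigma\langle|Y_j|\rangle-2\sigma k|\langle Y_j\rangle|-\cos^2\beta\,\|Y_j\|^2-\sin^2\beta\,\big\||Y_j|\big\|^2\Big).$$

\smallskip\noindent{\bf Step 5. The choice of $\phi$.}
Put $\nu=\cos^2\beta/(1-\sigma^2)\leq1$. We have $\sin\beta\geq\sigma$, $\sigma\leq\sin\frac\pi{12}$ and $\||Y_j|\|\leq\|Y_j\|$. Hence the two quadratic terms add up to at least $\nu\mathcal N(Y_j)$. Write $\langle|Y_j|\rangle=4C_0\sigma M_j$ and $|\langle Y_j\rangle|=4C_0\sigma m_j$. By Lemma~\ref{lem:circle},
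$$s\leq4C_0\sigma^2\sum_j\big(2M_j-2km_j-\nu(M_j^2-m_j^2)\big).$$
Choose $\phi$ so that $k=\min(2,\max_jm_j)$. Then each summand is at most $\nu^{-1}-km_j$. If $m_j\leq k$, this follows from $2M_j-\nu M_j^2\leq\nu^{-1}$. If $k=2$, it follows in the same way from $M_j\leq m_j+(M_j^2-m_j^2)^{1/2}$. So the sum is at most $2\nu^{-1}-k^2$. Finally,
$$\nu^{-1}-1=\frac{k^2\sigma^4}{\cos^2\phi\,\cos^4\beta}\leq\frac{k^2}2.$$
Therefore $s\leq8C_0\sigma^2$, which proves the proposition.
\end{proof}

\subsection{The lower bound}
Put $a_0=\frac{\sqrt3-1}2$ and $d_0=1-\frac{\sqrt3}2$, so that $2a_0+d_0=\kappa$. Let $\Omega$ be the closed L-shaped hexagon with the vertices
$$(0,0),\ (d_0,0),\ (d_0,-a_0),\ (-a_0,-a_0),\ (-a_0,d_0),\ (0,d_0).$$
The next lemma solves the continuum limit of \eqref{eq:Q} by a hodograph transformation.

\begin{lemma}\label{lem:pde}
There is a function $\varphi\in C^1(\Omega)$, of class $C^2$ in the interior, such that
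$$e^{\varphi_{xx}}+e^{\varphi_{yy}}=1,$$
$\varphi(r,0)=\varphi(0,r)=\kappa h(d_0-r)$ for $0\leq r\leq d_0$, and $\varphi=0$ on the other four sides. Near each point $(r,0)$ with $0<r<d_0$, we have $e^{\varphi_{yy}}\geq c|y|$ and $e^{\varphi_{xx}}\geq c$ for some $c>0$.
\end{lemma}
\begin{proof}
For $\im\omega>0$ write $\tan3\omega=e^{t+i\vartheta}$, with $0<\vartheta<\pi$. Define $X$, with the upper sign, and $Y$, with the lower sign, locally by
\begin{equation}\label{eq:XY}
\frac{3i}{4\pi}\oint\Big(\frac{|\cos3\omega|}{\cos3\xi}\pm\frac{|\sin3\omega|}{\sin3\xi}\Big)\frac{\cos\xi\,d\xi}{\sqrt{\sin3(\xi-\omega)\sin3(\xi-\bar\omega)}}.
\end{equation}
The contour goes once counterclockwise around the segment $[\bar\omega,\omega]$, stays in the strip $|\re(\xi-\omega)|<\frac\pi3$, and avoids $\frac\pi6\Z$. The root is positive for real $\xi>\re\omega$. The residues at the points of $\frac\pi6\Z$ off the segment are locally constant in $\omega$. So $dX$ and $dY$ do not depend on the contour, and they integrate to functions $X,Y$ on the half-plane.

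With $z=\tan3\xi$ and $r=e^t$, the integrand depends on $\omega$ only through the factor $(z\pm r)(z^2-2zr\cos\vartheta+r^2)^{-1/2}$. Differentiating this factor, we find
\begin{equation}\label{eq:system}Y_\vartheta=-\tan\tfrac\vartheta2\,X_t,\qquad X_\vartheta=\cot\tfrac\vartheta2\,Y_t.\end{equation}
Near a real point $\omega$ the contour can be kept fixed. There $X$ and $Y$ are smooth functions of $(r,r\cos\vartheta)$, or of $(r^{-1},r^{-1}\cos\vartheta)$ if $\tan3\omega=\infty$. So they are continuous up to the real axis, and near it, by \eqref{eq:system},
\begin{equation}\label{eq:bounds}
\frac{X_\vartheta}{\sin\vartheta},\quad\frac{Y_\vartheta}{\sin\vartheta},\quad\frac{X_t}{\cos^2\frac\vartheta2},\quad\frac{Y_t}{\sin^2\frac\vartheta2}\quad\text{are }O(e^{-|t|}).
\end{equation}
For real $\omega\notin\frac\pi6\Z$ and a small contour, \eqref{eq:XY} is a residue, equal to
$$-\tfrac12(\sgn\cos3\omega\pm\sgn\sin3\omega)\cos\omega.$$
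Normalize $X=Y=0$ at $\omega=0$. As $\omega$ runs through $[0,\pi]$, the point $(X,Y)$ then runs once around $\partial\Omega$ with speed $\sin\omega$, and passes the vertices in the listed order at the multiples of $\frac\pi6$.

The forms $dX,dY$ have period $\pi$ in $\omega$, and the boundary curve closes up. So $X,Y$ are functions of $e^{2i\omega}$ in the punctured unit disc. They have limits at the center. To see this, take two vertical lines as the contour and use
$$2\sin3(\xi-\omega)\sin3(\xi-\bar\omega)=\cosh(6\im\omega)-\cos6(\xi-\re\omega).$$
As $\im\omega\to\infty$, the quotients of $|\cos3\omega|$ and $|\sin3\omega|$ by the root tend boundedly to $\pm1$ on these lines, and dominated convergence applies.

By \eqref{eq:system}, $X-iY$ is locally quasiregular. The center, where $\vartheta\to\frac\pi2$, is a removable singularity. By Sto\"\i low's factorization \cite{AIM09} and the argument principle, $(X,Y)$ is a homeomorphism of the closed disc onto $\Omega$, whose inverse is in $W^{1,2}_{\rm loc}$ in the interior. We may thus regard $t$ and $\vartheta$ as continuous functions of $(x,y)$ in the interior of $\Omega$. The equations \eqref{eq:system} say that the forms
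$$\log\cos^2\tfrac\vartheta2\,dx+(t-\tfrac h2)\,dy,\qquad(t-\tfrac h2)\,dx+\log\sin^2\tfrac\vartheta2\,dy$$
are closed. As their coefficients are continuous, they are $d\varphi_x$ and $d\varphi_y$ for a $C^2$ function $\varphi$, which solves the equation.

By \eqref{eq:bounds}, $\nabla\varphi$ extends continuously to $\Omega$. Along each side the tangential derivative of $\varphi$ is constant, and the other partial derivative changes at the rate $t-\frac h2$. On the boundary $t=\log|\tan3\omega|$, and with $u=\cos\omega$,
$$t=\tfrac12\log(1-u^2)+\log|u^2-\tfrac14|-\log|u|-\log|u^2-\tfrac34|.$$
Elementary integration gives
$$\int_0^{1/2}t\,du=\frac h4,\qquad\int_0^{\sqrt3/2}t\,du=-\frac{\sqrt3\,h}4.$$
So the integral of $t-\frac h2$ is $0$ over the bottom side, and $-\kappa h$ over the side $x=d_0$. Normalize $\varphi$ and $\nabla\varphi$ to vanish at $(-a_0,-a_0)$. Then $\varphi=0$ on these two sides and $\varphi_x(d_0,0)=-\kappa h$, which gives the values of $\varphi(r,0)$. The other three sides are treated in the same way, using $\omega\mapsto\pi-\omega$. The last claim holds because near the side $y=0$ we have $\vartheta\to0$ and, by \eqref{eq:bounds}, $|y|=O(\vartheta^2)$.
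\end{proof}

\begin{prop}\label{prop:lower}
For $a=b=\lfloor a_0n\rfloor$ and $d=\lfloor d_0n\rfloor$, we have $$\liminf_{n\to\infty}L^{-1}\log\Lambda\geq h.$$
\end{prop}
\begin{proof}
We use a comparison argument in the manner of \cite{BS91}. Suppose that $L^{-1}\log\Lambda\to\lambda h$ along a subsequence, with $0\leq\lambda<1$. Put
$$\varphi_n\Big(\frac{i-a}n,\frac{j-b}n\Big)=n^{-2}\log\tau(i,j),\qquad(i,j)\in\mathcal D\cap\Z^2.$$
By \eqref{eq:Q}, the second difference quotients satisfy $e^{\Delta_x\varphi_n}+e^{\Delta_y\varphi_n}=1$. By Lemma~\ref{lem:Q}, the boundary values of $\varphi_n$ converge to those of $\lambda\varphi$, and $\varphi_n$ is nonnegative and concave along rows and columns. Hence for each $\eta>0$ we have $\varphi_n\geq\lambda\varphi-\eta$ in a fixed neighborhood of $\partial\Omega$, for all large $n$.

Let $\chi\geq0$ be smooth, equal to $1$ near $0$, and supported in $(-d_0,d_0)$. The function $\zeta=y^-\chi(x)\chi(y)$ vanishes on $\partial\Omega$ and has a convex kink along $y=0$. Put $\mu=\min(e^{\varphi_{xx}},e^{\varphi_{yy}})$. By the last claim of Lemma~\ref{lem:pde}, $|\zeta_{xx}|+|\zeta_{yy}|\leq C\mu$ off the kink. So for a small fixed $\varepsilon>0$, the function $v=\lambda\varphi+\varepsilon\zeta$ satisfies
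$$e^{v_{xx}}+e^{v_{yy}}\geq\big(1+(2^{1-\lambda}-1)\mu\big)e^{-C\varepsilon\mu}>1.$$
The kink only increases $\Delta_yv$. Therefore $e^{\Delta_xv}+e^{\Delta_yv}>1$ on any compact subset of the interior for large $n$, and $v-\varphi_n$ cannot attain its maximum there. It follows that $v\leq\varphi_n+o(1)$ everywhere.

By concavity of $\varphi_n$ on the column $x=0$, this gives $v(0,-r)\leq\lambda\kappa h(d_0+r)$ for $0<r<a_0$. But $\varphi$ is $C^1$ up to the origin, so that $v(0,-r)=\lambda\kappa h(d_0+r)+\varepsilon r+o(r)$ as $r\to0$. This is a contradiction.
\end{proof}

\subsection{From cylinders to the plane}
\begin{proof}[Proof of Theorem \ref{thm:entropy}]
The puzzles of the plane form a $\Z^2$-subshift of finite type, and $K^{-2}\log Z(K)$ converges to its topological entropy. Cutting a cylinder into $K\times K$ blocks gives $\log\Lambda\leq LK^{-2}\log Z(K)+O(K)$. By Proposition~\ref{prop:lower}, the topological entropy is at least $h$.

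Let $\mu$ be an ergodic invariant measure with entropy $h(\mu)$, and let $\bar a,\bar d,\bar b$ be the probabilities of $0,1,2$ on a horizontal edge. It suffices to prove that
\begin{equation}\label{eq:hmu}h(\mu)\leq\Theta(\bar a,\bar b,\bar d).\end{equation}
Indeed, the first claim of the theorem then follows from \eqref{eq:max} and the variational principle \cite{Mi76}. The second follows from the case of equality in \eqref{eq:max}, applied to the ergodic components and to each of the three directions.

The operator $R$ only permutes letters. So the number of occurrences of a letter in a horizontal interval changes by at most one from a row to the next. The frequencies of the letters along a row are therefore invariant under all translations, and almost surely equal $\bar a,\bar d,\bar b$.

Fix a small $\varepsilon>0$, let $n\to\infty$, and put $M=\lfloor\varepsilon n\rfloor$. For a suitable $r=o(n)$, the following holds with probability tending to one. The top and bottom words of the $n\times M$ parallelogram contain only letters of positive frequency, and in each of their prefixes the number of each letter is within $r$ of its expectation. So at least $e^{(h(\mu)-o(1))nM}$ puzzles on the parallelogram have this property.

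Using Lemma~\ref{lem:pad} twice, join both slanted sides of each of these puzzles to a fixed puzzle of height $M$ with bottom word $012$. This gives puzzles on a cylinder of circumference $L=n+8M+3$, whose rows contain all three letters. There are at most $9^L$ pairs of boundary words. So some pair $w,v$ obtained in this way has $T^M(w,v)\geq e^{(h(\mu)-o(1))nM}$. Since $T^M(w,v)\psi(v)\leq\Lambda^M\psi(w)$, we get
\begin{equation}\label{eq:ratio}(h(\mu)-o(1))\,nM\leq M\log\Lambda+\log\psi(w)-\log\psi(v).\end{equation}

Any rearrangement of an interval of length $l$ can be made in $l$ rounds of disjoint adjacent transpositions, by the odd-even transposition sort \cite[Section~5.3.4]{Kn98}. By Lemma~\ref{lem:comm}, rearranging disjoint intervals of length at most $l$ and of total length $m$ thus changes $\log\psi$ by at most $lm\log(3eL/m)$.

Choose $l$ with $r=o(l)$ and $l=o(n)$, and call the multiples of $l$ in $[l,n-l]$ cut points. First rearrange $w$ in the intervals of length $l$ centered at the cut points, so that the prefix ending at each cut point has the same content as in $v$. This is possible, because each half of such an interval contains far more than $r$ copies of every letter of positive frequency. Then rearrange the intervals into which the cut points divide the word, to obtain $v$. All of them have length $l$, except for the last one, which has length $O(\varepsilon n)$. Hence
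$$|\log\psi(w)-\log\psi(v)|\leq o(n^2)+O\big(\varepsilon^2\log\tfrac1\varepsilon\big)n^2.$$
The frequencies of the letters in $w$ are within $O(\varepsilon)$ of $\bar a,\bar d,\bar b$. Divide \eqref{eq:ratio} by $nM$, apply Proposition~\ref{prop:upper} along a subsequence, and let $\varepsilon\to0$. This proves \eqref{eq:hmu}.
\end{proof}

\section{Examples}\label{s:examples}
In this section we turn puzzles into curved graphs. In the first two examples, every ball of radius $3$ is isometric to a ball in a cone of total angle between $\frac{7\pi}6$ and $2\pi$. This ensures that the graphs are tessellations. Otherwise two segments, each joining two vertices within a face, would enclose the apex. One of them would subtend an angle of at least $\frac{7\pi}{12}$, and so be longer than $\sqrt2$.

\begin{example}[Capped tubes]\label{ex:tube}
Given $\varepsilon>0$, use Proposition~\ref{prop:lower} to fix $a=b$ and $d$ large with $\log\Lambda\geq(h-\frac\varepsilon2)L$. The left and right Perron vectors of $H$ are positive eigenvectors of $T$. So the stochastic matrix $T(w,v)\psi(v)/(\Lambda\psi(w))$ has a positive stationary measure, and all its states are recurrent. Hence $T^M(w_*,w_*)\geq c\Lambda^M$ for all large multiples $M$ of some period. Take any of these cylinders.

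We close its top, which reads $0^a1^d2^a$. Over $1^d$ put a lattice triangle with all horizontal edges labeled $1$. Over $0^a$ put a parallelogram of height $d$ with all edges labeled $0$. In the square-triangle tiling, the new boundary consists of four straight segments of lengths $d,a,d,a$, in the directions $60^\circ,0^\circ,-30^\circ,30^\circ$. Its inner angles are $120^\circ,150^\circ,240^\circ,210^\circ$. Glue in an $a\times d$ rectangle of unit squares. The four corners get the curvatures $\frac5{12},\frac4{12},\frac1{12},\frac2{12}$, and all other vertices are flat.

By a half turn, a bottom which reads $2^a1^d0^a$ can be closed in the same way. From this word, $a$ rows of (R1) lead to a rotation of $w_*$. So we can close both ends, and we obtain graphs in $\ST$ with $LM+O(L^2)$ vertices and diameter at most $2M+O(L)$. Each graph arises $O(LM)$ times, since the graph with a marked flag determines the puzzle. Given $\delta>0$, we may take $L>3/\delta$. Then $\sharp\,\mathcal G(n,\delta)\geq e^{(h-\varepsilon)n}$ for all large $n$.
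\end{example}

\begin{example}[Graphs attaining the first gap]\label{ex:gap}
Take any puzzle on a parallelogram. By Lemma~\ref{lem:pad} it extends to a horizontal strip in which all edges far to the left are labeled $0$, and all horizontal edges far to the right are labeled $1$. Continue upwards by (R2), and downwards by its mirror image in a horizontal line. We obtain a puzzle of the plane in which all horizontal edges in some sector of angle $120^\circ$, far to the right, are labeled $1$.

In the square-triangle tiling this sector is a quadrant filled with squares. Replace it by a sector of angle $60^\circ$ filled with triangles. The result is a graph in $\ST$ with a single curved vertex, of curvature $\frac1{12}$, and it contains the given patch.
\end{example}

\begin{example}[Thin tubes]\label{ex:thin}
Stack triangular prisms and antiprisms in any order, and take the boundary surface. This gives $2^{n/3-O(1)}$ graphs in $\ST$ with at most $n$ vertices. Since $\frac13\log2>h$, Theorem~\ref{mainthm} fails without the condition on the diameter.
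\end{example}

\section{Applications}\label{s:app}
\subsection{Finite graphs}
We first extend Theorem~\ref{thm:entropy} to flat discs of arbitrary shape.

\begin{lemma}\label{lem:disc}
For every $\varepsilon>0$ there are $\delta,c>0$ such that the following holds for large $n$. There are at most $e^{(h+\varepsilon)n}$ flat discs with at most $n$ vertices and at most $\delta n$ boundary edges. All but $e^{(h-c)n}$ of them have $(2\sqrt3-3)n$ squares and $(8-4\sqrt3)n$ triangles, up to an error $\varepsilon n$.
\end{lemma}
\begin{proof}
Label the disc and develop it into the lattice as in Section~\ref{s:puzzles}. It has at most $2n$ small triangles, and its vertex degrees are bounded. Divide the lattice into $K\times K$ cells. Call a part of the disc a block if it is mapped isomorphically onto a cell. Blocks have disjoint interiors, so there are at most $n/K^2$ of them. Every triangle at distance more than $2K$ from the boundary lies in a block.

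Erasing the interiors of the blocks thus leaves a labeled planar map with $O(n/K)+C_K\delta n$ edges. The number of planar maps is at most exponential in the number of edges \cite{Tu63}, and each block can be refilled in at most $Z(K)$ ways. Taking $K$ large and then $\delta$ small proves the first claim.

Put $\eta=\varepsilon/20$. Call a puzzle on a cell atypical if its proportion of triangles $012$ differs from $2\sqrt3-3$ by more than $\eta$. For some $c'>0$ and all large $K$, there are at most $e^{(h-c')K^2}$ atypical puzzles. Otherwise, average over translations the uniform measures on those which deviate in one fixed direction. As in \cite{Mi76}, a limit of these averages would be an invariant measure with entropy $h$ and the wrong frequency of the label $1$, contrary to Theorem~\ref{thm:entropy}.

A disc which violates the second claim has fewer than $(1-\eta)n/K^2$ blocks, or at least $\eta n/K^2$ atypical blocks. The latter can be placed in at most $2^{n/K^2}$ ways. In both cases the count above decreases by a factor exponential in $n$, at a rate independent of $K$ when $K$ is large. This proves the lemma.
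\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The lower bound is Example~\ref{ex:tube}. Let $G\in\mathcal G(n,\delta)$. Its curvatures are multiples of $\frac1{12}$ and add up to $2$, so it has at most $24$ curved vertices. They lie on a tree in $G$ with at most $24\delta n$ edges. Cutting along this tree gives a flat disc with at most $(1+24\delta)n$ vertices and at most $48\delta n$ boundary edges. The graph is recovered from the disc and a noncrossing pairing of its boundary edges, for which there are $e^{O(\delta n)}$ choices. So Lemma~\ref{lem:disc} gives the upper bound.

In the same way, for small $\delta$ at most $e^{(h-c)n}$ of the graphs have the wrong numbers of faces, where $c>0$ depends only on $\varepsilon$. By Example~\ref{ex:tube}, applied with $c/2$ in place of $\varepsilon$, they form an exponentially small fraction of $\mathcal G(n,\delta)$.
\end{proof}

\subsection{Infinite graphs}
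A \emph{patch} of a planar graph is a union of closed faces which is homeomorphic to a closed disc. Let $\mathcal P_k(n,\delta)$ be the set of isomorphism classes of patches with at most $n$ vertices and at most $\delta n$ boundary edges which occur in infinite graphs $G\in\ST$ with $\Phi(G)=\frac k{12}$.

\begin{corollary}\label{coro:infinite}
Let $\varepsilon>0$. For all small $\delta>0$ and all large $n$, we have $\sharp\,\mathcal P_k(n,\delta)\leq e^{(h+\varepsilon)n}$ for $0\leq k\leq11$. For the flat graphs and for the graphs attaining the first gap, that is, for $k=0$ and $k=1$, we also have $\sharp\,\mathcal P_k(n,\delta)\geq e^{(h-\varepsilon)n}$.
\end{corollary}
\begin{proof}
The surface $S(G)$ is asymptotic to a cone of total angle $2\pi(1-\frac k{12})$. By volume comparison, each of its balls of radius $r$ has area at least $\pi r^2/12$. So each of the at most $11$ curved vertices of a patch is within distance $O(\sqrt n)$ of its boundary. Cutting along $O(\sqrt n)$ edges turns the patch into a flat disc, and Lemma~\ref{lem:disc} gives the upper bound.

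For the lower bound, take the puzzles on a $K\times K$ parallelogram with $K=\lfloor\sqrt n\rfloor-4$, and complete the squares which are cut by its boundary. By Example~\ref{ex:gap}, the resulting patches occur both for $k=0$ and for $k=1$. Each of them arises $O(n)$ times, and $Z(K)=e^{(h+o(1))n}$ by Theorem~\ref{thm:entropy}.
\end{proof}

\end{document}
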